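\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\hH}{\widehat{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bH}{\overline{\mathcal{H}}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Wh}{{\rm W}}
\newcommand{\D}{{\rm D}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
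\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\bc}{bc}

\title{Non-vanishing of Tate cohomology and the base change bijection
modulo $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $E/F$ be a cyclic extension of $p$-adic fields of prime degree
$\ell\neq p$, and let $G$ be a connected reductive $F$-group. We prove
that every Galois-fixed irreducible $\overline{\F}_\ell$-representation of
$G(E)$ has non-zero Tate cohomology, and that these representations are in
bijection with the irreducible $\overline{\F}_\ell$-representations of
$G(F)$, compatibly with the linkage of Treumann and Venkatesh. This
establishes local cyclic descent modulo $\ell$. There is no restriction on
$p$ or on the depth. The hypothesis on $\ell$ is explicit: it is empty for
$\GL_n$, and it excludes only $\ell=2$ for classical groups. For $\GL_n$ we
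prove that the Tate cohomology of every Galois-fixed irreducible
representation is irreducible, and we compute it. An example shows that
irreducibility fails for ${\rm Sp}_4$.
\end{abstract}
\maketitle

\section{Introduction}
Fix a finite extension $F$ of $\mathbb{Q}_p$, a prime $\ell\ne p$, and a
cyclic extension $E/F$ of degree $\ell$ with Galois group
$\Gamma=\langle\sigma\rangle$. Let $G$ be a connected reductive $F$-group,
and let $\Pi$ be an irreducible smooth $\overline{\F}_\ell$-representation
of $G(E)$ whose isomorphism class is fixed by $\Gamma$. Then $\Gamma$ acts
on $\Pi$, and $G(F)$ acts on the two Tate cohomology groups $\hH^i(\Pi)$.
Treumann and Venkatesh \cite[Conjecture 6.3]{TV} conjectured that these
groups have finite length, and that $\Pi$ is, up to a Frobenius twist, a
base change of each of their constituents. The first assertion was proved
by Dhar and Nadimpalli \cite{DN3} (see \cite{DN4} for other automorphisms).
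The second was proved by Feng \cite{Fe1,Fe2}, in terms of the
Genestier--Lafforgue and Fargues--Scholze parameters. Feng also showed that
the parameter of any irreducible representation of $G(F)$ restricts to the
parameter of some irreducible representation of $G(E)$.

The conjecture only bounds $\hH^i(\Pi)$ from above, and it says nothing
about $\Pi$ if these groups vanish. Thus it leaves open the other half of
cyclic base change, namely \emph{descent}: does every $\Gamma$-fixed $\Pi$
come from $G(F)$? The problems of proving that Tate cohomology is non-zero,
and of computing it, are raised in \cite[Section 1]{DN3} and
\cite[Section 1.3]{Co}. The answers known to us concern two kinds of
representations. Generic representations are treated through their
Whittaker or Kirillov models in \cite{Ro,DN1,DN2,DN3}. Cuspidal
representations with an explicit construction (depth-zero, toral, or
obtained from Yu's construction) are treated, under various hypotheses, in
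\cite{BFHKT,Fe2,Co,CF,Dh}.

In this article we treat all irreducible representations. Let
$(X^*,\Phi,X_*,\Phi^\vee)$ be the absolute root datum of $G$. We make the
following hypothesis, which we call (H).
\begin{enumerate}
\item[(H1)] The prime $\ell$ is good for $\Phi$, and the groups
$X^*/\Z\Phi$ and $X_*/\Z\Phi^\vee$ have no $\ell$-torsion.
\item[(H2)] The group $G$ splits over an extension of $F$ of degree prime
to $\ell$.
\end{enumerate}
Condition (H1) says that $\ell$ is pretty good in the sense of \cite{Her}.
Hypothesis (H) holds for every $\ell$ if $G=\GL_n$, for every odd $\ell$ if
$G$ is an inner form of a symplectic, special orthogonal or unitary group,
and for any $G$ if $\ell>\max(5,1+{\rm rank}\,X^*)$. The prime $\ell$ need
not be banal, and $E/F$ may be ramified. Our main result is the following.

\begin{theorem}\label{intro_main}
Assume {\rm (H)}.
\begin{enumerate}
\item For every $\Pi\in\Irr(G(E))^\Gamma$, both $\hH^0(\Pi)$ and
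$\hH^1(\Pi)$ are non-zero.
\item There is a bijection $\bc:\Irr(G(F))\to\Irr(G(E))^\Gamma$ such that,
for every $\pi$, the Frobenius twist $\pi^{(\ell)}$ is a subquotient of
$\hH^0(\bc(\pi))$ and of $\hH^1(\bc(\pi))$.
\item There is a unique linear isomorphism
$\D:\F_\ell[\Irr(G(E))^\Gamma]\to\F_\ell[\Irr(G(F))]$ such that
$$\Tr(f\mid\Pi)=\Tr\big(f|_{G(F)}\mid\D(\Pi)\big)$$
for all $\Gamma$-invariant $f\in C_c^\infty(G(E),\overline{\F}_\ell)$, the
Haar measures being normalised as in \S\ref{ss_brauer}.
\end{enumerate}
\end{theorem}

With Feng's theorem, this shows that the Fargues--Scholze parameter of
every $\Gamma$-fixed $\Pi$ is the restriction of the parameter of a
representation of $G(F)$, and that the corresponding packets match in size
(Corollary \ref{cor_FS}). The isomorphism $\D$ is canonical. The bijection
$\bc$ is extracted from it, and we do not claim that $\bc$ is canonical in
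general. Theorem \ref{intro_main} is a $p$-adic counterpart of the
Glauberman correspondence \cite{Gl} for finite groups of order prime to
$\ell$, which Alperin and Dade described by Tate cohomology (see
\cite[Section 1.4]{Co}).

The proof, completed in Section \ref{sec_main}, uses no classification of
representations. Its model is Brauer's count of modular representations by
means of conjugacy classes. The role of the classes is played by the
cocentres $\bH_F$ and $\bH_E$ of the Hecke algebras of $G(F)$ and $G(E)$
over $\overline{\F}_\ell$. In Sections \ref{sec_conj} and
\ref{sec_cocentre} we prove:

\begin{theorem}\label{intro_cocentre}
Under {\rm (H)}, there is a natural isomorphism $\bH_F\simeq\hH^0(\bH_E)$.
\end{theorem}

Its surjectivity gives the injectivity of $\D$. Its injectivity gives the
surjectivity of $\D$, after completion over the Bernstein centre. As in
\cite{Fe2}, the invariant part of the centre of $G(E)$ is made to act on
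representations of $G(F)$; we also use the finiteness theorem of
\cite{DHKM}.

In Sections \ref{sec_irr} and \ref{sec_llc} we determine Tate cohomology
completely for $\GL_n$. The irreducible representations of $\GL_n(F)$ are
the representations $Z(\fm)$ attached to multisegments $\fm$. Restriction
of Langlands parameters to the Weil group of $E$ turns $\fm$ into a
multisegment $\fm_E$.

\begin{theorem}\label{intro_gln}
Let $G=\GL_n$, and let $\ell\neq p$ be arbitrary. For every
$\Pi\in\Irr(\GL_n(E))^\Gamma$, the representations $\hH^0(\Pi)$ and
$\hH^1(\Pi)$ are isomorphic and irreducible. The map $\Pi\mapsto\hH^0(\Pi)$
is a bijection onto $\Irr(\GL_n(F))$, and
$$\hH^0(Z(\fm_E))\simeq Z(\fm)^{(\ell)}$$
for every multisegment $\fm$.
\end{theorem}

Irreducibility was known for lifts of cuspidal representations
\cite{Ro,DN1,DN3}. For generic representations, \cite{DN1,DN2,DN3} identify
the generic constituent, under hypotheses on $\ell$ or on the depth. The
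new point is that Tate cohomology is exact along suitable filtrations of
induced representations. We prove this by deforming the inducing data, and
then count constituents with affine Hecke algebras.

Section \ref{sec_ex} contains three examples. The first two show that
non-vanishing can fail without (H1) or without (H2). The third shows that
Tate cohomology can be reducible for ${\rm Sp}_4$, although (H) holds.

\subsection*{Notations}
\begin{enumerate}
\item We put $k=\overline{\F}_\ell$, and $\Lambda$ is the ring of Witt
vectors of $k$. The residue fields of $F$ and $E$ have $q_F$ and $q_E$
elements; note that $q_E\equiv q_F \pmod \ell$.
\item Representations are smooth and, unless otherwise stated, over $k$.
The set of isomorphism classes of irreducible ones is $\Irr$. These are
admissible, and their characters are linearly independent \cite{V96}. We
put $V^{(\ell)}=V\otimes_{k,{\rm Frob}}k$.
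\item For a representation $V$ of $G(E)$, the twist $V^\sigma$ is the same
space with $g$ acting through $\sigma^{-1}(g)$. An \emph{equivariant}
representation is a representation of $G(E)\rtimes\Gamma$. Each
$\Pi\in\Irr(G(E))^\Gamma$ is equivariant in exactly one way
\cite[Proposition 6.1]{TV}.
\item The letter $K$ denotes a $\Gamma$-stable open pro-$p$ subgroup of
$G(E)$. These subgroups form a basis of neighbourhoods of $1$.
\end{enumerate}

\section{Tate cohomology and the Brauer homomorphism}\label{sec_prelim}
This section collects the formal properties of Tate cohomology that we
need, and defines the map $\D$. Hypothesis (H) is not used.

\subsection{}
Put $\partial=\sigma-1$, so that $\partial^{\ell-1}$ is the norm element of
$k[\Gamma]$. For a $k[\Gamma]$-module $V$ and $1\le j\le \ell-1$, set
$$\hH^0(V)=\frac{\Ker\partial}{\Img\partial^{\ell-1}},\qquad
\hH^1(V)=\frac{\Ker\partial^{\ell-1}}{\Img\partial},\qquad
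T_j(V)=\frac{\Ker\partial\cap\Img\partial^{j-1}}
{\Ker\partial\cap\Img\partial^{j}}.$$
The map $\partial^{j-1}$ identifies $\Ker\partial^j/\Ker\partial^{j-1}$
with $\Ker\partial\cap\Img\partial^{j-1}$. It follows that both $\hH^0(V)$
and $\hH^1(V)$ have natural filtrations with graded pieces
$T_1(V),\dots,T_{\ell-1}(V)$. It also follows that, if $\dim V<\infty$ and
$a\in\End_\Gamma(V)$, then
\begin{equation}\label{eq_jordan}
\Tr(a\mid V)=\sum_{j=1}^{\ell-1}j\,\Tr(a\mid T_j(V)).
\end{equation}

A \emph{permutation module} is the direct sum of a trivial and a free
$k[\Gamma]$-module. Looking at Jordan blocks, one sees that $V$ is a
permutation module if and only if the map $\hH^0(V)\to\hH^1(V)$ induced by
the identity is bijective. In that case $T_1(V)=\hH^0(V)$ and the other
$T_j(V)$ vanish. Permutation modules are stable under tensor products, and
on them $\hH^0$ commutes with tensor products.

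\subsection{}\label{ss_sheaf}
Let $\mathcal F$ be a $\Gamma$-equivariant sheaf of $k$-vector spaces on a
locally compact totally disconnected space $X$. By
\cite[Proposition 3.3]{TV}, the $i$-th Tate cohomology of its space of
compactly supported sections is the space of compactly supported sections
of a sheaf on $X^\Gamma$, with stalks $\hH^i(\mathcal F_x)$. In particular
$\hH^0(C_c^\infty(X))=C_c^\infty(X^\Gamma)$, and for a parabolic
$F$-subgroup $P$ we have
\begin{equation}\label{eq_ind}
\hH^i\big(\Ind_{P(E)}^{G(E)}V\big)=\Ind_{P(F)}^{G(F)}\hH^i(V),
\end{equation}
where $\Ind$ is unnormalised induction.

\subsection{}\label{ss_brauer}
Since $\ell\neq p$, a $\Gamma$-stable coset $gK$ has a fixed point: count
modulo $\ell$ in its finite quotients and pass to the limit. Hence
$(G(E)/K)^\Gamma=G(F)/K^\Gamma$, and
$[K:K']\equiv[K^\Gamma:K'^\Gamma]\pmod\ell$ for $K'\subset K$. We may
therefore fix $k$-valued Haar measures with $\mu_E(K)=\mu_F(K^\Gamma)\ne0$
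for all $K$. Let $\cH_E$ and $\cH_F$ be the Hecke algebras
$C_c^\infty(G(E),k)$ and $C_c^\infty(G(F),k)$, and let $e_K$ be the
idempotent attached to $K$. Restriction of functions is the \emph{Brauer
homomorphism} $\Br:\cH_E^\Gamma\to\cH_F$ of \cite[Section 4]{TV}. It
identifies $\hH^0(\cH_E)$ with $\cH_F$, and $\Br(e_K)=e_{K^\Gamma}$.

Part (1) of the next lemma goes back to \cite{TV}. The injectivity in part
(2) is proved in \cite[Section 3]{DN3}.

\begin{lemma}\label{lem_brauer}
Let $V$ be an equivariant representation.
\begin{enumerate}
\item An element $f\in\cH_E^\Gamma$ acts on $\hH^i(V)$ as $\Br(f)$ does.
The map $\Br$ is an algebra homomorphism.
\item Let $U$ be the unipotent radical of a parabolic $F$-subgroup, and let
$\psi$ be a $\Gamma$-invariant character of $U(E)$. Then the natural map
$\hH^i(V)_{U(F),\psi}\to\hH^i(V_{U(E),\psi})$ is an isomorphism.
\end{enumerate}
\end{lemma}
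\begin{proof}
Represent a class by $v\in V$, and choose $K$ such that $v\in V^K$ and $f$
is right $K$-invariant. Then $f$ acts as
$\mu_E(K)\sum_{g\in G(E)/K}f(g)\,ge_K$. The cosets which are not fixed by
$\Gamma$ contribute an operator of the form $\sum_j\sigma^ja\sigma^{-j}$,
and such an operator kills Tate cohomology. The fixed cosets contribute the
action of $\Br(f)$ on the class of $v$. Taking $V=\cH_E$ shows that $\Br$
is multiplicative.

For (2), write $U(E)$ as an increasing union of $\Gamma$-stable compact
open subgroups $U_n$. They are pro-$p$ groups. Let $e_n$ be the projector
onto the $\psi$-isotypic part for $U_n$, so that
$V_{U(E),\psi}=\varinjlim e_nV$. By the argument just given, $e_n$ acts on
$\hH^i(V)$ as the $\psi$-projector for $U_n^\Gamma$. The claim follows,
because $\hH^i$ commutes with direct summands and filtered colimits.
\end{proof}

\subsection{}
Let $V$ be an equivariant representation of finite length. Then $\hH^i(V)$
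has finite length \cite{DN3}. An irreducible equivariant representation
either is irreducible under $G(E)$, or is induced from $G(E)$ and hence
free over $k[\Gamma]$. The long exact sequence therefore gives:

\begin{lemma}\label{lem_subq}
Every constituent of $\hH^i(V)$ is a constituent of $\hH^i(\Pi)$ for some
$\Gamma$-fixed irreducible $G(E)$-subquotient $\Pi$ of $V$.\qed
\end{lemma}

For $\Pi\in\Irr(G(E))^\Gamma$ we define, in the Grothendieck group of
$G(F)$ modulo $\ell$,
$$\D(\Pi)=\sum_{j=1}^{\ell-1}j\,[T_j(\Pi)]
=\sum_{\pi\in\Irr(G(F))}m(\Pi,\pi)\,[\pi],\qquad m(\Pi,\pi)\in\F_\ell.$$
If $m(\Pi,\pi)\neq0$, then $\pi$ occurs in both $\hH^0(\Pi)$ and
$\hH^1(\Pi)$. Lemma \ref{lem_brauer}(1) gives
$T_j(\Pi^K)=T_j(\Pi)^{K^\Gamma}$. So \eqref{eq_jordan}, applied to $\Pi^K$
for small $K$, gives
\begin{equation}\label{eq_trace}
\Tr(f\mid\Pi)=\sum_\pi m(\Pi,\pi)\Tr(\Br(f)\mid\pi),\qquad
f\in\cH_E^\Gamma.
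\end{equation}
Since $\Br$ is surjective, this identity characterises $\D$.

\section{Galois descent of conjugacy classes}\label{sec_conj}
In this section and the next two, we assume (H). We show here that the
conjugacy classes of $G(F)$ correspond bijectively to the $\Gamma$-stable
conjugacy classes of $G(E)$.

\subsection{Centralisers}
Let $W$ be the Weyl group of $\Phi$, and let $\Theta$ be the image of the
absolute Galois group of $F$ in the automorphism group of the based root
datum. By (H2), the order of $\Theta$ is prime to $\ell$.

\begin{lemma}\label{lem_lattice}
The lattice $X_\ell=X_*\otimes\Z_\ell$ is a direct summand of a
$\Z_\ell[W\rtimes\Theta]$-lattice which has a basis permuted by the group.
\end{lemma}
\begin{proof}
It suffices to prove this for a subgroup of index prime to $\ell$. As
$\ell$ is good, there is a standard parabolic subsystem $\Phi_J$, with
components of type $A$, such that $[W:W_J]$ is prime to $\ell$. Indeed, one
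takes $A_n$ in $A_n$, one takes $A_{n-1}$ in $B_n$, $C_n$ or $D_n$, and in
an exceptional component one takes $A_{\ell-1}$ if $\ell$ divides the order
of its Weyl group and the empty system otherwise.

Write $W_J=\prod_iS_{n_i}$, and let $M=\bigoplus_i\Z_\ell^{n_i}$ with its
standard basis $e_{ia}$. By (H1) the quotient $X^*/\Z\Phi_J$ has no
$\ell$-torsion. So there is $\omega_i\in X_\ell$ which pairs to $1$ with
the first simple root of the $i$-th component, and to $0$ with the other
simple roots of $\Phi_J$. The assignment $e_{i1}\mapsto\omega_i$ defines a
$W_J$-map $\alpha:M\to X_\ell$ sending $e_{ia}-e_{ib}$ to the corresponding
coroot. The transpose of the analogous map $M\to X^*\otimes\Z_\ell$ is a
$W_J$-map $\beta:X_\ell\to M$ sending this coroot back to $e_{ia}-e_{ib}$.
Thus $1-\alpha\beta$ factors through $M'=X_\ell/\Z_\ell\Phi_J^\vee$, which
is torsion-free with trivial $W_J$-action. So the identity of $X_\ell$
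factors through $M\oplus M'$.
\end{proof}

Let $S$ be a connected linear algebraic group over a $p$-adic field $F_1$.
We recall three facts from \cite[Theorem 1.2, Lemma 10.2]{Ko86} and
\cite[Section 5]{Bo98}. The set $H^1(F_1,S)$ is functorially a finite
abelian group, being the first hypercohomology group of a complex of tori.
If $S$ is a torus, it is the torsion subgroup of the Galois coinvariants of
$X_*(S)$. In general it is a quotient of $H^1(F_1,T_S)$ for some maximal
torus $T_S\subset S$.

\begin{lemma}\label{lem_cent}
Let $F_1/F$ be finite, let $G'$ be an inner form of $G_{F_1}$, and let $S$
be the centraliser of an element $x\in G'(F_1)$. Then the orders of
$\pi_0(S)$ and $H^1(F_1,S^\circ)$ are prime to $\ell$. If $F_1=F$, the
restriction map $H^1(F,S^\circ)\to H^1(E,S^\circ)^\Gamma$ is bijective.
\end{lemma}
\begin{proof}
Let $x=su$ be the Jordan decomposition, and put $M=Z_{G'}(s)^\circ$. The
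order of $\pi_0(Z_{G'}(s))$ divides that of the torsion subgroup of
$X_*/\Z\Phi^\vee$ \cite[II.4]{SpSt}. The roots of $M$ form a closed
subsystem $\Phi_M$. Since $\ell$ is good for $\Phi$, it is good for
$\Phi_M$, and $\Z\Phi/\Z\Phi_M$ has no $\ell$-torsion \cite[I.4]{SpSt}.
Hence $X^*/\Z\Phi_M$ has no $\ell$-torsion, and $|\pi_0(Z(M))|$ is prime to
$\ell$. Finally, only bad primes divide the order of the component group of
a unipotent centraliser in the adjoint group of $M$
\cite[Chapters 6 and 8]{CM}. So $|\pi_0(S)|$ is prime to $\ell$.

Let $T_S$ be any maximal $F_1$-torus of $S^\circ=Z_M(u)^\circ$, and put
$L=Z_M(T_S)$. As $u\in L$, the torus $Z(L)^\circ$ lies in $S^\circ$, so it
equals $T_S$. Choose a maximal $F_1$-torus $T$ of $L$; it is maximal in
$G'$. Then $X_*(T_S)=X_*(T)^{W_L}$, and the Galois group acts on
$X_*(T)\simeq X_*$ through a subgroup of $W\rtimes\Theta$ which normalises
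$W_L$. If a lattice has a permuted basis, so do its invariants under a
normal subgroup, and its coinvariants are torsion-free. By Lemma
\ref{lem_lattice}, the Galois coinvariants of $X_*(T_S)$ have no
$\ell$-torsion. This proves the assertion on $H^1(F_1,S^\circ)$. The last
assertion follows from the cases $F_1=F$ and $F_1=E$, by restriction and
corestriction.
\end{proof}

\subsection{}
We need two existence theorems. The first is due to Steinberg and Kottwitz
\cite[Section 4]{Ko82}: in a quasi-split group with simply connected
derived group, over a field of characteristic zero, every conjugacy class
defined over the field has a rational point.

The second is due to Borovoi \cite[Sections 5--7]{Bo93}. Let $Y$ be a
homogeneous space of $G$ over the $p$-adic field $F$, with connected
stabilisers. The maximal toric quotient of a geometric stabiliser has a
natural $F$-form $C$, and $Y$ defines a class $\eta(Y)\in H^2(F,C)$ which
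dies over every extension where $Y$ has a point. If $\eta(Y)=0$, there are
a $G$-torsor $P$ over $F$ and a $G$-equivariant $F$-morphism $P\to Y$.

\begin{theorem}\label{thm_conj}
Every $\Gamma$-stable conjugacy class $O$ of $G(E)$ meets $G(F)$ in exactly
one conjugacy class of $G(F)$.
\end{theorem}
\begin{proof}
Fix $x\in O$ with centraliser $S$. Suppose first that $x$ and $gxg^{-1}$
lie in $G(F)$, with $g\in G(E)$. Then $g^{-1}\sigma g$ is an element of
order $\ell$ of $S(E)\rtimes\Gamma$. By Lemma \ref{lem_cent} and Sylow's
theorem for $(S(E)/S^\circ(E))\rtimes\Gamma$, we may change $g$ within
$gS(E)$ so that $g^{-1}\sigma(g)\in S^\circ(E)$. This cocycle is a
coboundary, because $H^1(F,S^\circ)\to H^1(E,S^\circ)$ is injective. So
$g\in G(F)S(E)$, which proves uniqueness.

Now let $x\in O$ be arbitrary. Its centraliser in $G(E)\rtimes\Gamma$ maps
onto $\Gamma$. Since $|\pi_0(S)|$ is prime to $\ell$, this centraliser
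contains an element $g\sigma$ with $(g\sigma)^\ell\in S^\circ(E)$. Then
$hS^\circ\mapsto\sigma(h)g^{-1}S^\circ$ is a descent datum on
$G_E/S^\circ$. It defines a homogeneous space $Y$ over $F$, in which the
$G(E)$-orbit $O_Y$ of the base point is $\Gamma$-stable. The geometric
class $X$ of $x$ is defined over $F$. The map $hS^\circ\mapsto hxh^{-1}$ is
a finite \'etale $F$-morphism $Y\to X$ of degree prime to $\ell$, and it
sends $O_Y$ to $O$. It suffices to find an $F$-point in $O_Y$.

By (H2), we may choose a Sylow pro-$\ell$ subgroup of the absolute Galois
group of $F$ whose fixed field $F'$ splits $G$. Take the preimage in $X_*$
of a complement to the torsion subgroup of $X_*/\Z\Phi^\vee$. It defines an
isogeny $G_1\to G_{F'}$ of split groups, of degree prime to $\ell$, where
$G_1$ has simply connected derived group. The kernel permutes transitively
the geometric classes of $G_1$ above $X$. Their number is thus prime to
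$\ell$, so one of them is defined over $F'$. By the theorem of Steinberg
and Kottwitz, $X(F')\neq\emptyset$. A fibre of $Y\to X$ has cardinality
prime to $\ell$, so $Y(F')\neq\emptyset$. As $Y(E)\ne\emptyset$ too, the
class $\eta(Y)$ is killed by two coprime integers, and it vanishes.

For $F_1\in\{F,E\}$, let $\mathcal Y(F_1)$ be the set of isomorphism
classes of pairs consisting of a $G$-torsor over $F_1$ and an equivariant
map from it to $Y$. The pairs with trivial torsor are the $G(F_1)$-orbits
in $Y(F_1)$. By Borovoi's theorem there is a pair $P\to Y$ over $F$. The
composite $P\to X$ is an $F$-point $x'$ of the inner form
$G'={\rm Aut}(P)$, and the automorphism group of the pair is
$Z_{G'}(x')^\circ$. So $\mathcal Y(F_1)=H^1(F_1,Z_{G'}(x')^\circ)$, and
Lemma \ref{lem_cent} shows that $\mathcal Y(F)\to\mathcal Y(E)^\Gamma$ is
bijective. Thus $O_Y$ comes from a pair over $F$. The torsor of this pair
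is trivial over $E$, hence over $F$, by Lemma \ref{lem_cent} for the
element $1$. This gives the required point.
\end{proof}

\section{Tate cohomology of the cocentre}\label{sec_cocentre}
The cocentre $\bH_E=\cH_E/[\cH_E,\cH_E]$ is also the space of coinvariants
of $\cH_E$ under conjugation by $G(E)$, and likewise over $F$. The
composite $\cH_F=\hH^0(\cH_E)\to\hH^0(\bH_E)$ is $G(F)$-invariant. It
induces a map
$$\iota:\bH_F\longrightarrow\hH^0(\bH_E),\qquad [\Br(f)]\longmapsto[f].$$
We prove that $\iota$ is bijective by localising over the adjoint quotient
$\chi:G\to\mathfrak c=G/\!/G$.

\subsection{}
For a locally closed subset $Z\subset G(E)$ which is invariant under
conjugation, and a ring $R$, let $\cC(Z,R)$ be the module of
$G(E)$-coinvariants of $C_c^\infty(Z,R)$. Its formation commutes with
extension of scalars. A fibre $X$ of $G(E)\to\mathfrak c(E)$ is a finite
union of conjugacy classes. The following lemma is an integrality property
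of orbital integrals, of the kind studied in \cite{VW}.

\begin{lemma}\label{lem_free}
\begin{enumerate}
\item If $O$ is the class of $x$, then $\cC(O,\Lambda)$ is free of rank
one, generated by the characteristic function of the $K$-orbit of $x$.
\item If $Z\subset X$ is open and invariant, then $\cC(Z,\Lambda)$ is free,
of rank equal to the number of classes in $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
The module $C_c^\infty(O,\Lambda)$ is spanned by the characteristic
functions of orbits of open pro-$p$ subgroups. If $K_2$ is open and normal
in such a subgroup $K_1$, then a $K_1$-orbit is a disjoint union of
translates of one $K_2$-orbit, and their number is a power of $p$. So all
these functions have the same image in $\cC(O,\Lambda)$, up to units. Thus
$\cC(O,\Lambda)$ is cyclic, and the invariant measure on $O$ shows that it
is free.

If $Z$ contains $n$ classes, right exactness of coinvariants now shows that
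$\cC(Z,\Lambda)$ is generated by $n$ elements. By the theorem of Deligne
and Ranga Rao \cite{Ra}, all orbital integrals on $G(E)$ converge. They
give $n$ linearly independent invariant functionals on
$C_c^\infty(Z,\mathbb C)$. So $\cC(Z,\Lambda)$ has rank at least $n$, and
it is free of rank $n$.
\end{proof}

\subsection{}
We can now prove Theorem \ref{intro_cocentre}.

\begin{theorem}\label{thm_cocentre}
The map $\iota:\bH_F\to\hH^0(\bH_E)$ is an isomorphism.
\end{theorem}
\begin{proof}
The algebra $C_c^\infty(\mathfrak c(E),k)$ acts on $\cH_E$ by pointwise
multiplication, and this action commutes with conjugation. Hence $\bH_E$ is
the space of compactly supported sections of an equivariant sheaf on
$\mathfrak c(E)$, whose stalk at $a$ is $\cC(\chi^{-1}(a),k)$
\cite[Sections 1--2]{BZ}. The same holds over $F$. By \S\ref{ss_sheaf}, the
map $\iota$ comes from a morphism of sheaves on $\mathfrak c(F)$, and we
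may work with stalks.

Fix $a\in\mathfrak c(F)$, and let $X\subset G(E)$ be its fibre. For every
$\Gamma$-stable invariant locally closed $Z\subset X$, we have a map
$$\iota_Z:C_c^\infty(Z^\Gamma,k)_{G(F)}\longrightarrow\hH^0(\cC(Z,k)),$$
defined in the same way as $\iota$. We must show that $\iota_X$ is
bijective. Order the classes by decreasing dimension. This gives
$\Gamma$-stable open subsets $\emptyset=X_0\subset\dots\subset X_r=X$ such
that each $Z_i=X_i\setminus X_{i-1}$ is a single $\Gamma$-orbit of classes.
Each of these classes is open in $Z_i$.

If $Z_i$ consists of $\ell$ classes, then
$\cC(Z_i,\Lambda)\simeq\Lambda[\Gamma]$, and the source and target of
$\iota_{Z_i}$ vanish. Otherwise $Z_i^\Gamma$ is one $G(F)$-class, by
Theorem \ref{thm_conj}. The $K$-orbit of a point of $Z_i^\Gamma$ is
$\Gamma$-stable. By Lemma \ref{lem_free}(1), the module $\cC(Z_i,\Lambda)$
is therefore trivial of rank one, and $\iota_{Z_i}$ is onto. Its source is
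one-dimensional, by the same lemma over $F$. So $\iota_{Z_i}$ is bijective
in both cases.

By Lemma \ref{lem_free} and a comparison of ranks, the sequence
$$0\to\cC(X_{i-1},\Lambda)\to\cC(X_i,\Lambda)\to\cC(Z_i,\Lambda)\to0$$
is exact on the left as well as on the right. Since
$H^1(\Gamma,\Lambda)=H^1(\Gamma,\Lambda[\Gamma])=0$, induction on $i$ shows
that it splits $\Gamma$-equivariantly, and that its terms are sums of
copies of $\Lambda$ and $\Lambda[\Gamma]$. So it stays exact after reducing
modulo $\ell$ and applying $\hH^0$. The corresponding sequence of
$G(F)$-coinvariants is right exact. A diagram chase now shows, by induction
on $i$, that $\iota_{X_i}$ is bijective.
\end{proof}

\section{Non-vanishing and the base change bijection}\label{sec_main}
We show that the matrix $(m(\Pi,\pi))$ is a direct sum of finite invertible
matrices. We treat its rows first and then its columns.

\subsection{}
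The surjectivity of $\iota$ says that every $\Gamma$-fixed class in $\bH_E$
is represented by a $\Gamma$-invariant function.

\begin{proposition}\label{prop_rows}
The elements $\D(\Pi)$, for $\Pi\in\Irr(G(E))^\Gamma$, are linearly
independent.
\end{proposition}
\begin{proof}
Let $\Pi_1,\dots,\Pi_s$ be distinct, and choose $K$ with all
$\Pi_j^K\neq0$. The algebra $e_K\cH_Ee_K$ maps onto
$\prod_j\End(\Pi_j^K)$. So it contains an element $a$ with
$\Tr(a\sigma\mid\Pi_j^K)=\delta_{1j}$. Put
$f=a*\sigma(a)*\dots*\sigma^{\ell-1}(a)$. This element acts as
$(a\sigma)^\ell$. In characteristic $\ell$ we obtain
$$\Tr(f\mid\Pi_j)=\Tr(a\sigma\mid\Pi_j^K)^\ell=\delta_{1j}.$$
The element $\sigma(f)$ is obtained from $f$ by a cyclic permutation of the
factors, so the class of $f$ in $\bH_E$ is fixed by $\Gamma$. By Theorem
\ref{thm_cocentre}, it is the class of some $f'\in\cH_E^\Gamma$. Now
\eqref{eq_trace} gives $\Tr(\Br(f')\mid\D(\Pi_j))=\delta_{1j}$. As the
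numbering of the $\Pi_j$ is arbitrary, the proposition follows.
\end{proof}

\subsection{}
The category of representations of $G(E)$ is the product of its
subcategories of given depth (\cite[II.5]{V96}, \cite[Appendix A]{Da09}).
Let $\varepsilon$ be the central idempotent of one of these factors; it is
$\Gamma$-invariant. If $K$ is small enough, the factor is equivalent to the
category of modules over $A=e\cH_Ee$, where $e=\varepsilon e_K$. By
\cite[Theorem 1.1]{DHKM}, its centre $\mathfrak Z$ is a finitely generated
$k$-algebra and $A$ is a finite $\mathfrak Z$-module. Hence
$R=\mathfrak Z^\Gamma$ is finitely generated, and $A$ and $A^\Gamma$ are
finite over $R$.

The algebra $\cH_F$ is the direct sum, over all $\varepsilon$, of the
two-sided ideals $\cH_F^\varepsilon=\hH^0(\varepsilon\cH_E)$, and
$\cH_F^\varepsilon$ is an $R$-algebra. The map $\iota$ is accordingly a
direct sum of $R$-linear isomorphisms
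$\bH_F^\varepsilon\to\hH^0(\varepsilon\bH_E)$.

By Schur's lemma, each irreducible representation of $G(E)$ or of $G(F)$
determines an idempotent $\varepsilon$ and a maximal ideal $\mathfrak a$ of
$R$. Fix $(\varepsilon,\mathfrak a)$, and let $\cP_E$ and $\cP_F$ be the
corresponding sets of irreducible representations. The set $\cP_E$ is
$\Gamma$-stable. It is finite, being the set of simple
$A/\mathfrak aA$-modules. If $\Pi\in\cP_E^\Gamma$, then the constituents of
$\hH^i(\Pi)$ lie in $\cP_F$, by Lemma \ref{lem_brauer}(1). So the matrix
$(m(\Pi,\pi))$ is the direct sum of its blocks indexed by
$\cP_E^\Gamma\times\cP_F$.

\begin{proposition}\label{prop_cols}
The functions $m(\,\cdot\,,\pi)$ on $\cP_E^\Gamma$, for $\pi\in\cP_F$, are
linearly independent.
\end{proposition}
\begin{proof}
Suppose that $\sum_jc_j\,m(\,\cdot\,,\pi_j)=0$, with $\pi_1,\dots,\pi_s$
distinct. Shrink $K$ so that all $\pi_j^{K^\Gamma}\ne0$. Let $\widehat R$
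be the completion of $R$ at $\mathfrak a$, and put
$\widehat A=A\otimes_R\widehat R$. The algebras $\widehat A$ and
$\widehat A^\Gamma=A^\Gamma\otimes_R\widehat R$ are finite over
$\widehat R$, hence semiperfect.

The map $\Br$ sends $A^\Gamma$ onto
$e_{K^\Gamma}\cH_F^\varepsilon e_{K^\Gamma}$. So the non-zero spaces
$\pi^{K^\Gamma}$, for $\pi\in\cP_F$, are pairwise non-isomorphic simple
$\widehat A^\Gamma$-modules. Choose an idempotent $a_j\in\widehat A^\Gamma$
which has rank one on $\pi_j^{K^\Gamma}$ and kills the other simple
modules. Put $a=\sum_jc_ja_j$. For $\Pi\in\cP_E^\Gamma$ and
$f\in A^\Gamma$, both sides of \eqref{eq_trace} depend only on $f$ modulo
$\mathfrak aA^\Gamma$. So the identity applies to $a$, and
\begin{equation}\label{eq_vanish}
\Tr(a\mid\Pi^K)=\sum_jc_j\,m(\Pi,\pi_j)=0,\qquad\Pi\in\cP_E^\Gamma.
\end{equation}

The simple $\widehat A$-modules are the $\Pi^K$ with $\Pi\in\cP_E$. The
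primitive idempotents of $\widehat A$ belonging to a given $\Pi$ are
conjugate. They have a common class $p_\Pi$ in
$\widehat A/[\widehat A,\widehat A]$, and $\sigma(p_\Pi)=p_{\Pi^\sigma}$.
Decomposing each $a_j$ into primitive idempotents of $\widehat A$, we find
$$[a]=\sum_{\Pi\in\cP_E}\Tr(a\mid\Pi^K)\,p_\Pi .$$
The coefficients are constant on $\Gamma$-orbits because $a$ is invariant,
and they vanish at fixed points by \eqref{eq_vanish}. So $[a]$ is a norm.

Since $\widehat R$ is flat over $R$, Theorem \ref{thm_cocentre} gives an
isomorphism
$$\bH_F^\varepsilon\otimes_R\widehat R\simeq
\hH^0(\varepsilon\bH_E\otimes_R\widehat R).$$
It takes the class of $\Br(a)$ to the class of $a$, which is zero. The
character of $\pi_j$ is an $R$-linear map
$\bH_F^\varepsilon\to R/\mathfrak a=k$, so it extends to the left-hand
side. Its value on $\Br(a)$ is $c_j$. Hence $c_j=0$.
\end{proof}

\subsection{}
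We combine the two propositions.

\begin{proof}[Proof of Theorem \ref{intro_main}]
The block of $(m(\Pi,\pi))$ indexed by $\cP_E^\Gamma\times\cP_F$ has
finitely many rows. Its rows are independent and its columns are
independent, so it is square and invertible. With \eqref{eq_trace}, this
proves (3). In particular $\D(\Pi)\neq0$, which proves (1).

The determinant of each block has a non-zero term. Choosing one in each
block, we get a bijection $b:\Irr(G(F))\to\Irr(G(E))^\Gamma$ with
$m(b(\pi),\pi)\neq0$ for all $\pi$. Then $\bc(\pi)=b(\pi^{(\ell)})$
satisfies (2).
\end{proof}

Let $\varphi_\pi$ denote the semisimple parameter of Fargues and Scholze
\cite{FS}, and let $\mathcal W_E$ be the Weil group of $E$. For base
change, Feng's theorem \cite[Theorem 1.3.1 and Section 1.4]{Fe2} states
that $\varphi_{\Pi^{(\ell)}}$ is the semisimplified restriction of
$\varphi_\pi$ to $\mathcal W_E$ whenever $\pi$ is a constituent of
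$\hH^i(\Pi)$. The current version of that preprint allows every
$\ell\neq p$. We use it only for the next statement.

\begin{corollary}\label{cor_FS}
Assume {\rm (H)}, and let $\varphi$ be a semisimple parameter for $G_E$
over $k$. Then $\bc$ restricts to a bijection
$$\{\pi\in\Irr(G(F)):(\varphi_\pi|_{\mathcal W_E})^{\rm ss}\sim\varphi\}
\longrightarrow\{\Pi\in\Irr(G(E))^\Gamma:\varphi_\Pi\sim\varphi\}.$$
\end{corollary}
\begin{proof}
Define $\Pi$ by $\Pi^{(\ell)}=\bc(\pi)$. Then $\pi$ is a constituent of
$\hH^0(\Pi)$, so
$\varphi_{\bc(\pi)}\sim(\varphi_\pi|_{\mathcal W_E})^{\rm ss}$.
\end{proof}

\section{Irreducibility for \texorpdfstring{$\GL_n$}{GL(n)}}\label{sec_irr}
In this section $G=\GL_n$, so that (H) holds for every $\ell\neq p$. We
prove the first two assertions of Theorem \ref{intro_gln}.

\subsection{Recollections}
Over either field, put $\nu=|\det|$. For representations $V_i$ of
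$\GL_{n_i}$, put $V_1\times V_2=\Ind(V_1\nu^{n_2}\otimes V_2)$, induced
from the standard parabolic subgroup. This becomes normalised induction
when every representation of every $\GL_n$ is twisted by $\nu^{(1-n)/2}$.
For a composition $\lambda$ of $n$, let $r_\lambda$ be the Jacquet functor
which is left adjoint to this product.

Fix a non-trivial $\Gamma$-invariant additive character of $E$. Its
restriction to $F$ is non-trivial. Let $\Wh_\lambda(V)$ be the space of
Whittaker coinvariants of $r_\lambda(V)$, formed with these characters. As
$\nu$ takes values in $\F_\ell$, the restriction of $\nu_E$ to $\GL_n(F)$
is $\nu_F^\ell=\nu_F$. Lemma \ref{lem_brauer}(2) therefore shows that
$\hH^i$ commutes with $r_\lambda$ and with $\Wh_\lambda$. By
\eqref{eq_ind}, if $V_1$ and $V_2$ are equivariant and are permutation
modules, then so is $V_1\times V_2$, and
\begin{equation}\label{eq_prod}
\hH^0(V_1\times V_2)=\hH^0(V_1)\times\hH^0(V_2).
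\end{equation}

Cuspidal representations will be irreducible. The \emph{inertial class} of
a cuspidal $\rho$ is the set of its unramified twists, and its \emph{line}
is $\{\rho\nu^a:a\in\Z\}$. We use the following results of Vign\'eras
\cite{V96,V98}; see also \cite{MS1,MS2,SeSt}.
\begin{enumerate}
\item[(G1)] The functors $\Wh_\lambda$ are exact, and they do not all
vanish on a non-zero representation. For $\pi$ irreducible,
$\dim\Wh_{(n)}(\pi)\le1$, and $\pi$ is called generic if equality holds.
There is a natural isomorphism
$\Wh_{(n_1+n_2)}(V_1\times V_2)\simeq
\Wh_{(n_1)}(V_1)\otimes\Wh_{(n_2)}(V_2)$. Each multiset $\fs$ of
supercuspidal representations is the supercuspidal support of exactly one
generic representation $\St(\fs)$. A cuspidal representation is generic,
and its supercuspidal support lies in one inertial class.
\item[(G2)] An irreducible representation embeds in the product of its
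cuspidal support in some order, and is a quotient of this product in some
order. A product of irreducible representations whose cuspidal supports lie
in pairwise distinct lines is irreducible, and it does not depend on the
order of the factors. Every irreducible representation is uniquely such a
product.
\item[(G3)] The category of representations decomposes into blocks, indexed
by the inertial classes of supercuspidal supports.
\item[(G4)] Let $\rho$ be a cuspidal representation of $\GL_m$ over a field
with residual cardinality $q$, and let $n(\rho)$ be the number of
unramified characters fixing $\rho$. Call a constituent of
$\rho\nu^{a_1}\times\dots\times\rho\nu^{a_r}$ \emph{visible} if it is not
killed by $r_{(m,\dots,m)}$, or equivalently by $\Wh_{(m,\dots,m)}$. The
number of visible constituents, with multiplicity, depends only on the
integers $a_j$ and on $v=q^{n(\rho)}\in k$.
\end{enumerate}
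In (G4), the number is the length of the principal series module, with
parameter determined by $(v^{a_j})$, of the affine Hecke algebra of $\GL_r$
with parameter $v$; see \cite[Section 4]{MS2}. There the parameter is
written $q(\rho)=q^{f(\rho)}$. It equals $v$ in $k$, since
$f(\rho)/n(\rho)$ is a power of $\ell$.

\subsection{}
Fix a cuspidal representation $\rho$ of $\GL_m(E)$. Suppose that
$\rho^\sigma\simeq\rho\chi$ with $\chi$ unramified. Then
$\rho\chi^\ell\simeq\rho$. As $\chi$ has finite order prime to $\ell$, we
get $\rho^\sigma\simeq\rho$. Applying this remark to the supercuspidal
support of $\rho$, and using (G1), we see that there are two cases. Either
$\rho^\sigma\simeq\rho$, and we put $d=1$; or the supercuspidal supports of
the $\rho^{\sigma^i}$ lie in $\ell$ distinct inertial classes, and we put
$d=\ell$. Set
$$\cN(V)=V\times V^\sigma\times\dots\times V^{\sigma^{d-1}}.$$
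By (G2), $\cN(\rho)$ is irreducible and $\Gamma$-fixed. The proof of the
next lemma follows \cite[Section 4]{DN3}.

\begin{lemma}\label{lem_cusp}
The representation $\cN(\rho)$ is a permutation module, and
$\varrho=\hH^0(\cN(\rho))$ is irreducible and cuspidal. It determines
$\cN(\rho)$, and $n(\varrho)=n(\rho)$.
\end{lemma}
\begin{proof}
By the geometric lemma, no proper Jacquet module of $\cN(\rho)$ has a
$\Gamma$-fixed constituent. By Lemma \ref{lem_subq}, the proper Jacquet
modules of $\hH^i(\cN(\rho))$ vanish. So all its constituents are cuspidal,
hence generic. Its space of Whittaker coinvariants is $\hH^i(k)=k$, so it
is irreducible. The map $\hH^0\to\hH^1$ is bijective on Whittaker
coinvariants, hence bijective.

Thus $\D(\cN(\rho))=[\varrho]$, and $\varrho$ determines $\cN(\rho)$ by
Proposition \ref{prop_rows}. Restriction is a bijection between the
$k$-valued unramified characters of $E^\times$ and of $F^\times$. Such a
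character fixes $\varrho$ if and only if it fixes $\cN(\rho)$, that is, if
and only if it fixes $\rho$.
\end{proof}

The following exactness property is the main step.

\begin{proposition}\label{prop_exact}
Put $I=\rho\nu^{a_1}\times\dots\times\rho\nu^{a_r}$ and
$I_F=\varrho\nu^{a_1}\times\dots\times\varrho\nu^{a_r}$. Let
$0=I_0\subset\dots\subset I_s=I$ be a composition series, with factors
$\tau_b=I_b/I_{b-1}$. Then:
\begin{enumerate}
\item each $\cN(\tau_b)$ is irreducible, $\Gamma$-fixed, and a permutation
module;
\item $\dim\Wh_{d\mu}(\hH^0(\cN(\tau_b)))=\dim\Wh_\mu(\tau_b)$ for every
composition $\mu$ of $rm$;
\item $I_F$ has an increasing filtration with successive quotients
$\hH^0(\cN(\tau_1)),\dots,\hH^0(\cN(\tau_s))$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: a deformation.} Let $\cO=k[[t]]$. Choose distinct
$c_1,\dots,c_r\in k^\times$, and let $\chi_j$ be the unramified character
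of $E^\times$ which takes a uniformiser to $1+c_jt$. Put
$\rho_j=\rho\nu^{a_j}\chi_j$, and form over $\cO$ the products
$$\mathbb I=\rho_1\times\dots\times\rho_r,\qquad
\mathbb J=\cN(\rho)\nu^{a_1}\chi_1\times\dots\times
\cN(\rho)\nu^{a_r}\chi_r.$$
The family $\mathbb J$ is equivariant. By \eqref{eq_prod},
$J=\mathbb J/t\mathbb J$ is a permutation module with $\hH^0(J)=I_F$.

Fix $\mu$. The geometric lemma filters $r_\mu(\mathbb I)$ by pieces indexed
by the ways $w$ of distributing $\rho_1,\dots,\rho_r$ among the blocks of
$\mu$. By (G1), each piece contributes a free $\cO$-module of rank one to
$\mathbb W=\Wh_\mu(\mathbb I)$. The pieces have distinct central
characters, by unique factorisation in $k[t]$. So the filtration splits
once $t$ is inverted, and
$$\mathbb W[1/t]=\bigoplus_wL_w$$
is a direct sum of lines. The same count over $F$ gives
\begin{equation}\label{eq_dim}
\dim\Wh_{d\mu}(I_F)=\dim\Wh_\mu(I).
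\end{equation}

\emph{Step 2: the case $d=1$.} Here $\mathbb I=\mathbb J$. The central
characters above are $\Gamma$-invariant, so $\sigma$ preserves each line
$L_w$. It acts on it by an $\ell$-th root of unity in $k((t))$, that is,
trivially. As $\mathbb W$ is torsion-free, $\sigma$ acts trivially on
$\mathbb W$, and hence on $\Wh_\mu(I)$. Therefore $I_b$ and $\sigma(I_b)$
have the same image in every $\Wh_\mu(I)$, and they are equal by (G1). Now
$\Gamma$ acts trivially on all $\Wh_\mu(I_b)$ and $\Wh_\mu(\tau_b)$. The
three assertions follow by applying the functors $\Wh_\mu$ and using (G1).

\emph{Step 3: the action of $\sigma$ when $d=\ell$.} Let
$V_0,\dots,V_{\ell-1}$ be subquotients of $I$, or let them all be
$\mathbb I$. Write
$$[V_0,\dots,V_{\ell-1}]=
V_0\times V_1^\sigma\times\dots\times V_{\ell-1}^{\sigma^{\ell-1}}.$$
The geometric lemma filters $r_\lambda[V_0,\dots,V_{\ell-1}]$ by pieces
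indexed by the decompositions $\lambda=\mu^0+\dots+\mu^{\ell-1}$ into
sequences of non-negative integers. Each piece is induced from
$\bigotimes_ir_{\mu^i}(V_i)^{\sigma^i}$. The pieces lie in distinct blocks,
so by (G3) the filtration splits naturally. Hence there is a natural
isomorphism
\begin{equation}\label{eq_split}
\Wh_\lambda[V_0,\dots,V_{\ell-1}]\simeq
\bigoplus_{\lambda=\mu^0+\dots+\mu^{\ell-1}}\ \bigotimes_i\Wh_{\mu^i}(V_i).
\end{equation}

In the same way, if the supercuspidal supports of $V$ and $V'$ have no
inertial class in common, then $V'\otimes V$ is naturally a summand of a
Jacquet module of $V\times V'$. Frobenius reciprocity gives a natural map
$V\times V'\to V'\times V$. For irreducible factors it is non-zero, hence
bijective by (G2). By exactness it is bijective for factors of finite
length. By Nakayama's lemma, applied to $K$-fixed vectors, it is bijective
for the families over $\cO$ considered here. We use these maps to identify
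$\mathbb J$ with $[\mathbb I,\dots,\mathbb I]$, and hence $J$ with
$\cN(I)$. They also give a natural isomorphism
$$\mathsf M:[V_0,\dots,V_{\ell-1}]^\sigma\longrightarrow
[V_{\ell-1},V_0,\dots,V_{\ell-2}].$$

The $r\ell$ cuspidal representations $\rho_j^{\sigma^i}$ are pairwise
non-isomorphic over $k((t))$. Frobenius reciprocity and the geometric lemma
therefore give $\End_{G(E)}(\mathbb J)=\cO$, for $\cO$-linear
endomorphisms. So the action of $\sigma$, which is an isomorphism
$\mathbb J^\sigma\to\mathbb J$, is a unit times $\mathsf M$. Reducing
modulo $t$, we obtain
\begin{equation}\label{eq_shift}
\sigma[I_{b_0},\dots,I_{b_{\ell-1}}]=
[I_{b_{\ell-1}},I_{b_0},\dots,I_{b_{\ell-2}}]
\end{equation}
inside $J$. In particular $J_b=\cN(I_b)$ is $\Gamma$-stable, and its
quotient $\cN(\tau_b)$, which is irreducible by (G2), is equivariant.

Filter $J_b$ according to the number of entries equal to $I_{b-1}$. The
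graded pieces are sums of terms $[V_0,\dots,V_{\ell-1}]$ with each
$V_i\in\{I_{b-1},\tau_b\}$. Apart from $J_{b-1}$ and $\cN(\tau_b)$, the
group $\Gamma$ permutes these terms freely. So
$\hH^i(J_b/J_{b-1})=\hH^i(\cN(\tau_b))$, and we have exact sequences
\begin{equation}\label{eq_seq}
\hH^i(J_{b-1})\longrightarrow\hH^i(J_b)\longrightarrow\hH^i(\cN(\tau_b)).
\end{equation}

\emph{Step 4: an upper bound.} The group $\Gamma$ permutes the blocks of
the Jacquet modules, so it permutes the summands of \eqref{eq_split}
cyclically. Hence $\Wh_\lambda(\hH^i(\cN(\tau_b)))$ vanishes unless
$\lambda=\ell\mu$ for some $\mu$. In that case it is
$\hH^i(\Wh_\mu(\tau_b)^{\otimes\ell})$. We claim that
\begin{equation}\label{eq_bound}
\dim\Wh_{\ell\mu}\big(\hH^i(\cN(\tau_b))\big)\le\dim\Wh_\mu(\tau_b).
\end{equation}

On the summand $\mathbb W^{\otimes\ell}$ of $\Wh_{\ell\mu}(\mathbb J)$,
write $\sigma=c\circ\gamma$, where $\gamma$ is the cyclic shift of the
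tensor factors. After inverting $t$, the corresponding summand of
$r_{\ell\mu}(\mathbb J)$ is a direct sum of representations indexed by
tuples $(w_0,\dots,w_{\ell-1})$, with Whittaker coinvariants
$\bigotimes_iL_{w_i}$. These representations are induced from pairwise
non-conjugate cuspidal data, so there are no non-zero maps between distinct
ones. Thus $\sigma$ permutes them, by shifting the tuple. So $c$ preserves
every line $\bigotimes_iL_{w_i}$.

Let $\mathcal B\subset\End_\cO(\mathbb W)$ be the algebra of endomorphisms
which preserve each $L_w$. It is commutative, and it is a direct summand as
an $\cO$-module. So $\mathcal B^{\otimes\ell}$ is saturated in
$\End_\cO(\mathbb W^{\otimes\ell})$, and it follows that
$c\in\mathcal B^{\otimes\ell}$.

Now reduce modulo $t$. Let $B$ be the image of $\mathcal B$ in
$\End(\Wh_\mu(I))$, and let $Q$ be the algebra of endomorphisms preserving
the flag $(\Wh_\mu(I_b))_b$. By \eqref{eq_shift}, the reduction $\bar c$
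preserves all tensor products of members of this flag. Hence
$$\bar c\in B^{\otimes\ell}\cap Q^{\otimes\ell}=(B\cap Q)^{\otimes\ell}.$$
The commutative algebra $B\cap Q$ preserves some complete flag $(U_j)$ in
$\Wh_\mu(\tau_b)$. So $\sigma$ permutes the tensor products of the $U_j$
cyclically. As at the end of Step 3, each quotient
$U_j^{\otimes\ell}/U_{j-1}^{\otimes\ell}$ is an extension of a line by a
free $k[\Gamma]$-module. Its Tate cohomology is one-dimensional, and
\eqref{eq_bound} follows.

\emph{Step 5: conclusion.} By \eqref{eq_dim}, \eqref{eq_seq} and
\eqref{eq_bound},
$$\dim\Wh_\mu(I)=\dim\Wh_{\ell\mu}(\hH^i(J))\le
\sum_b\dim\Wh_{\ell\mu}\big(\hH^i(\cN(\tau_b))\big)\le\dim\Wh_\mu(I).$$
So equality holds throughout, and this proves (2). It also shows that the
sequences \eqref{eq_seq} become short exact under every $\Wh_\lambda$. By
(G1) they are short exact, which proves (3). Finally, the isomorphism
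$\hH^0(J)\to\hH^1(J)$ respects the two resulting filtrations. Their
corresponding terms have the same dimension under every $\Wh_\lambda$. So
it induces isomorphisms $\hH^0(\cN(\tau_b))\to\hH^1(\cN(\tau_b))$, and (1)
follows.
\end{proof}

\begin{corollary}\label{cor_line}
Let $\tau$ be irreducible, with cuspidal support in the line of $\rho$.
Then $\hH^0(\cN(\tau))$ is irreducible, with cuspidal support in the line
of $\varrho$.
\end{corollary}
\begin{proof}
By (G2) we may choose $I$ and its composition series so that $\tau=\tau_1$.
We have $n(\varrho)=n(\rho)$ and $q_E\equiv q_F\pmod\ell$. So $I$ and $I_F$
have the same number of visible constituents, by (G4). If $\tau_b$ is
visible, then $\hH^0(\cN(\tau_b))$ has at least one visible constituent, by
Proposition \ref{prop_exact}(2). By part (3), it has exactly one. This
applies to $V=\hH^0(\cN(\tau))$.

Now $V$ embeds in $I_F$, so its irreducible subrepresentations are visible.
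Reorder the $a_j$ so that $\tau$ is a quotient of $I$. Then $V$ is a
quotient of the new $I_F$, so its irreducible quotients are visible as
well, as one sees by taking contragredients. If $V$ were reducible, it
would therefore have two visible constituents.
\end{proof}

\begin{theorem}\label{thm_irr}
Every $\Pi\in\Irr(\GL_n(E))^\Gamma$ is a permutation module, and
$\hH^0(\Pi)\simeq\hH^1(\Pi)$ is irreducible. The map
$\hH^0:\Irr(\GL_n(E))^\Gamma\to\Irr(\GL_n(F))$ is bijective.
\end{theorem}
\begin{proof}
Factor $\Pi$ as in (G2), and group the factors by $\Gamma$-orbits of lines.
This gives $\Pi=\cN(\tau^{1})\times\dots\times\cN(\tau^{s})$, where the
$\tau^j$ have cuspidal supports in lines from distinct orbits. By
Proposition \ref{prop_exact}(1) and \eqref{eq_prod}, $\Pi$ is a permutation
module, and $\hH^0(\Pi)$ is the product of the $\hH^0(\cN(\tau^j))$. These
are irreducible by Corollary \ref{cor_line}. Their lines are distinct by
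Lemma \ref{lem_cusp}, so their product is irreducible by (G2). Thus
$\D(\Pi)=[\hH^0(\Pi)]$. The isomorphism $\D$ sends basis elements to basis
elements, so it induces a bijection of the bases.
\end{proof}

\section{Comparison with the local Langlands correspondence}\label{sec_llc}
We now identify the bijection of Theorem \ref{thm_irr}. We begin with
supercuspidal representations, and then pass to multisegments.

\subsection{}
Vign\'eras \cite{V01} gave a bijection between the supercuspidal
representations of $\GL_m$ and the irreducible $m$-dimensional
representations of the Weil group over $k$. It is compatible with the
reduction modulo $\ell$ of supercuspidal supports and of semisimple
parameters. For a multiset $\fs$ of supercuspidal representations over $F$,
let $\fs_E$ be the multiset over $E$ obtained by restricting the parameters
to $\mathcal W_E$. If $\fs=\{\pi\}$, then by Clifford theory $\fs_E$ is the
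$\Gamma$-orbit of one supercuspidal $\rho$, with multiplicity one. We then
write $\pi_E=\cN(\rho)$.

\begin{proposition}\label{prop_sc}
For every supercuspidal representation $\pi$ of $\GL_m(F)$, we have
$\hH^0(\pi_E)\simeq\pi^{(\ell)}$.
\end{proposition}

Many cases of this proposition are in \cite{Ro,DN1,DN2,DN3}, and it can be
deduced from \cite{Fe2}. We give a short proof by characters.

\begin{proof}
We first show that $\varrho=\hH^0(\pi_E)$ is supercuspidal. Otherwise, by
Theorem \ref{thm_irr} and \eqref{eq_prod}, it is a constituent of
$\hH^0(\Pi_1\times\Pi_2)$ for some $\Gamma$-fixed irreducible
representations $\Pi_1,\Pi_2$ of smaller groups. By Lemma \ref{lem_subq}
and Theorem \ref{thm_irr}, $\pi_E$ is then a constituent of
$\Pi_1\times\Pi_2$. This is impossible, since its supercuspidal support is
a single $\Gamma$-orbit.

A supercuspidal $\xi$ is the reduction of an integral $\ell$-adic cuspidal
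representation $\widetilde\xi$ \cite[III.5]{V96}. Let $h\in\GL_m(F)$ be
regular elliptic. Being compact modulo the centre, it normalises
arbitrarily small subgroups $K$. For small such $K$, put
$\theta_\xi(h)=\Tr(h\mid\xi^{K^\Gamma})$. This is the reduction of the
value at $h$ of the character of $\widetilde\xi$. By a theorem of Dat
\cite{Da12}, the Jacquet--Langlands transfer of $\widetilde\xi$ to a
division algebra has irreducible reduction, and this reduction determines
$\xi$. Its trace function is locally constant, and it corresponds to
$(-1)^{m-1}\theta_\xi$ on regular elements. So $\xi$ is determined by the
values $\theta_\xi(h)$ at those elliptic $h$ for which $h^\ell$ is regular.

Let $\widetilde\Pi$ be the base change of $\widetilde\pi$. Its parameter is
the restriction of that of $\widetilde\pi$ \cite[Lemma VII.2.6]{HT}. It is
a product of integral cuspidal representations, and each of these has
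irreducible cuspidal reduction \cite[III.1]{V96}. Comparing supercuspidal
supports and using (G1), we see that $\widetilde\Pi$ reduces to $\pi_E$. By
Shintani's identity \cite[Chapter 1, Section 6]{AC}, there is an action of
$\Gamma$ on $\widetilde\Pi$ whose twisted character at $h\sigma$ equals the
character of $\widetilde\pi$ at $h^\ell$. We reduce this identity modulo
$\ell$, using a $\Gamma$-stable lattice. For small $K$ normalised by $h$,
we get
$$\theta_\pi(h^\ell)=\Tr(h\sigma\mid\pi_E^K)=\Tr(h\mid\pi_E^K)
=\theta_\varrho(h).$$
The second equality holds because $\sigma$ is unipotent and commutes with
$h$, and the third is \eqref{eq_jordan}. Finally
$\theta_\pi(h^\ell)=\theta_\pi(h)^\ell=\theta_{\pi^{(\ell)}}(h)$. Hence
$\varrho\simeq\pi^{(\ell)}$.
\end{proof}

\begin{corollary}\label{cor_generic}
For every multiset $\fs$ of supercuspidal representations over $F$, we have
$\hH^0(\St(\fs_E))\simeq\St(\fs)^{(\ell)}$.
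\end{corollary}
\begin{proof}
Let $V$ be the product of the $\pi_E$ for $\pi\in\fs$. By \eqref{eq_prod}
and Proposition \ref{prop_sc}, $\St(\fs)^{(\ell)}$ is a constituent of
$\hH^0(V)$. So it equals $\hH^0(\Pi)$ for a $\Gamma$-fixed constituent
$\Pi$ of $V$. Since $\hH^0$ commutes with $\Wh_{(n)}$, the representation
$\Pi$ is generic. Thus $\Pi=\St(\fs_E)$.
\end{proof}

\subsection{Multisegments}
A \emph{segment} of length $a$ is a sequence
$(\rho\nu^{1-a},\dots,\rho\nu^{-1},\rho)$ with $\rho$ supercuspidal, and a
\emph{multisegment} $\fm$ is a finite multiset of segments. Let $\fm^{i}$
be the multiset of the $i$-th terms from the end of its segments, and let
$\mu_i$ be the total degree of $\fm^i$. The multisets $\fm^1,\dots,\fm^t$
determine $\fm$, where $t$ is the greatest length of a segment. The
sequence $\mu_\fm=(\mu_1,\dots,\mu_t)$ is a partition.

There is a bijection $\fm\mapsto Z(\fm)$ from multisegments to irreducible
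representations, with the following two properties (\cite[V.9]{V98},
\cite[Section 9]{MS1}).
\begin{enumerate}
\item[(Z1)] If $\Wh_\lambda(Z(\fm))\neq0$, then $\mu_\fm$ dominates the
partition obtained by ordering $\lambda$.
\item[(Z2)] For $\lambda=(\mu_t,\dots,\mu_1)$, the representation
$r_\lambda(Z(\fm))$ has exactly one generic constituent, namely
$\St(\fm^t)\otimes\dots\otimes\St(\fm^1)$.
\end{enumerate}
These properties recover $\fm$ from $Z(\fm)$. In particular $Z$ commutes
with the action of $\Gamma$ and with Frobenius twists.

For $\fm$ over $F$, we define $\fm_E$ by replacing each segment ending in
$\pi$ by the segments of the same length ending in the members of
$\{\pi\}_E$. On the side of Weil--Deligne parameters, this is restriction
to $E$. We have $(\fm_E)^i=(\fm^i)_E$ and $\mu_{\fm_E}=\mu_\fm$.

\begin{proof}[Proof of Theorem \ref{intro_gln}]
After Theorem \ref{thm_irr}, only the formula remains to be proved. The
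representation $\Pi=Z(\fm_E)$ is $\Gamma$-fixed, and
$\hH^0(\Pi)=Z(\mathfrak n)$ for some $\mathfrak n$. For every $\lambda$ we
have $\Wh_\lambda(Z(\mathfrak n))=\hH^0(\Wh_\lambda(\Pi))$. This space
vanishes unless $\mu_\fm$ dominates the ordering of $\lambda$, and it is
one-dimensional for $\lambda=(\mu_t,\dots,\mu_1)$. By (Z1) and (Z2),
$\mu_{\mathfrak n}=\mu_\fm$.

Take this last $\lambda$. By Lemma \ref{lem_subq}, the generic constituent
of $r_\lambda(Z(\mathfrak n))=\hH^0(r_\lambda(\Pi))$ comes from a
constituent of $r_\lambda(\Pi)$, which must itself be generic. By (Z2) and
Corollary \ref{cor_generic},
$$\St(\mathfrak n^i)\simeq\hH^0\big(\St((\fm^i)_E)\big)
\simeq\St(\fm^i)^{(\ell)}$$
for all $i$. Hence $\mathfrak n=\fm^{(\ell)}$.
\end{proof}

\section{Three examples}\label{sec_ex}
The first two examples show that Theorem \ref{intro_main}(1) needs both
parts of (H). The third shows that the irreducibility in Theorem
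\ref{intro_gln} does not extend to all groups satisfying (H).

\subsection{Division algebras}
Let $G$ be the multiplicative group of a central division $F$-algebra of
degree $\ell$. Then (H1) holds, and $G(E)\simeq\GL_\ell(E)$. Let $\Pi$ be
an irreducible representation induced from an unramified character $\chi$
of a Borel subgroup $B\subset G(E)$. The normaliser of $B$ in
$G(E)\rtimes\Gamma$ is an extension of $\Gamma$ by $B$ which fixes $\chi$,
so $\chi$ extends to it. Thus $\Pi$ is the space of sections of an
equivariant sheaf on the set of Borel subgroups over $E$. There is no Borel
subgroup over $F$, so $\hH^i(\Pi)=0$ by \S\ref{ss_sheaf}.

\subsection{The group \texorpdfstring{${\rm SL}_2$}{SL(2)} with
\texorpdfstring{$\ell=2$}{l=2}}
Here (H2) holds. Take $E/F$ unramified, and let $\psi$ be a non-trivial
$\Gamma$-invariant additive character of $E$. The cuspidal constituent of
$C^\infty(\mathbb P^1(E),k)$ restricts to ${\rm SL}_2(E)$ as a sum of four
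irreducible representations \cite{HV}. Each is generic for
$x\mapsto\psi(ax)$ for exactly one of the four square classes $a$. The
group $\Gamma$ fixes every square class, hence each of the four
representations. But $F^\times$ meets only two of the classes. For the
other two representations, Lemma \ref{lem_brauer}(2) shows that the Tate
cohomology has zero coinvariants for every character of $U(F)$, where $U$
is the upper unitriangular subgroup. So the Tate cohomology vanishes.

\subsection{The group \texorpdfstring{${\rm Sp}_4$}{Sp(4)} with
\texorpdfstring{$\ell=3$}{l=3}}
Here (H) holds. Let $F=\mathbb Q_5$, and let $E/F$ be unramified. For $q$
odd with $3\mid q+1$, let $\tau_q$ be the unique generic constituent of the
permutation representation of ${\rm Sp}_4(\F_q)$ on its flag variety. By
the decomposition numbers of \cite{Wh,OW}, it is cuspidal, and
$$\dim\tau_q=q^4-q(q^2+1)+1-\alpha\,q(q-1)^2/2,$$
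where $\alpha=1$ if $9\nmid q+1$ and $\alpha=2$ otherwise. So
$\dim\tau_5=456$ is divisible by $3$, whereas
$\dim\tau_{125}\equiv2\pmod3$.

The results of Section \ref{sec_prelim} hold over finite fields, with the
same proofs. The argument of Corollary \ref{cor_generic} then shows that
$\tau_5$ is a constituent of $\hH^0(\tau_{125})$. If it were the only one,
\eqref{eq_jordan} would give $3\mid\dim\tau_{125}$. So $\hH^0(\tau_{125})$
is reducible.

Let $\Pi$ be the representation of ${\rm Sp}_4(E)$ compactly induced from
the inflation of $\tau_{125}$ to the standard hyperspecial subgroup. It is
$\Gamma$-fixed, and it is irreducible because $\tau_{125}$ is cuspidal
\cite{HV2}. By \S\ref{ss_sheaf}, $\hH^0(\Pi)$ contains the representation
compactly induced from $\hH^0(\tau_{125})$. So $\hH^0(\Pi)$ is reducible.

\end{document}
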